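\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\def\Ex{{\mathbb E}}
\def\er{{\mathbb R}}
\def\ve{\varepsilon}
\def\Log{\operatorname{Log}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\conv{\operatorname{conv}}
\def\HS{\mathrm{HS}}

\title[The distance between a normed space and its dual]{A Chevet-type inequality for block-diagonal matrices and the distance between a normed space and its dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Chevet-type inequality for weighted block-diagonal random orthogonal matrices, with a constant independent of the number and the sizes of the blocks.
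Combining it with a new orthogonal decomposition of normed spaces, we show that every $n$-dimensional real normed space $X$ satisfies $d(X,X^*)\le C d_X\log^2(2d_X)$, where $d_X=d(X,\ell_2^n)$.
Hence the largest Banach--Mazur distance between an $n$-dimensional space and its dual is $\sqrt n$, up to a factor of order $\log^2 n$.
This replaces the exponent $5/6$ of Bourgain and Milman by the optimal one.
We also determine, up to a logarithm, how far an $n$-dimensional space can be from all self-dual spaces.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{A Chevet-type bound for block-diagonal matrices}

Let $G$ be an $n\times n$ matrix with iid standard Gaussian entries and let $g$ be a standard Gaussian vector in $\er^n$. By Chevet's inequality \cite{Ch}, all nonempty bounded sets $S,T\subset\er^n$ satisfy
\begin{equation}
\label{eq:Chevet}
\Ex\sup_{s\in S,t\in T}\langle Gs,t\rangle
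\lesssim
\sup_{s\in S}\|s\|_2\,\Ex\sup_{t\in T}\langle g,t\rangle
+\sup_{t\in T}\|t\|_2\,\Ex\sup_{s\in S}\langle g,s\rangle .
\end{equation}
The notation $a\lesssim b$, or $b\gtrsim a$, always means that $a\le Cb$ with an absolute constant $C$. We also put $\Log x=\max\{1,\ln x\}$.

Estimate \eqref{eq:Chevet} remains true when $G$ is replaced by $\sqrt n$ times a Haar distributed orthogonal matrix. In this form it is a basic tool for bounding distances between normed spaces; see \cite{BG,DMT,TJ}.

Lata{\l}a and Strzelecka \cite{LS}, developing an argument from \cite{ALLPT}, obtained a two-sided version of \eqref{eq:Chevet} for Weibull matrices. The key step of their proof is to run a generic chaining on $S\otimes T$ along products of admissible sequences of $S$ and $T$, changing one factor at a time. This step uses only bilinearity and a bound for each of the two increments. It therefore applies to block-diagonal matrices with arbitrary weights, and this is the version we need.

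Let $E\subset\er^n$ be a nonzero subspace. Fix a symmetric orthogonal map $J$ of $E$ with $|\tr J|\le1$. By a \emph{random reflection} of $E$ we mean the map $U=\ve OJO^T$, where $O$ is Haar distributed on $SO(E)$ and $\ve$ is an independent symmetric sign. We extend $U$ by zero to $E^\perp$. Thus $U$ is a symmetric $n\times n$ matrix and $U^2$ is the orthogonal projection onto $E$. Whenever $\er^n=E_1\oplus\dots\oplus E_m$ is an orthogonal decomposition into nonzero subspaces, we write $k_r=\dim E_r$ and denote by $P_r$ the orthogonal projection onto $E_r$.

\begin{thm}
\label{thm:chevet}
Let $\er^n=E_1\oplus\dots\oplus E_m$ be an orthogonal decomposition and let $U_1,\dots,U_m$ be independent random reflections of $E_1,\dots,E_m$. Let $\beta_1,\dots,\beta_m>0$ and $B=\sum_r\beta_rP_r$. Then all nonempty bounded sets $S,T\subset\er^n$ satisfy
\[
\Ex\sup_{s\in S,t\in T}\sum_{r=1}^m\beta_r\sqrt{k_r}\,\langle U_rs,t\rangle
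\lesssim
\sup_{s\in S}\|s\|_2\,\Ex\sup_{t\in T}\langle Bg,t\rangle
+\sup_{t\in T}\|t\|_2\,\Ex\sup_{s\in S}\langle Bg,s\rangle .
\]
\end{thm}

The inverse of the matrix $\sum_r\beta_r\sqrt{k_r}U_r$ has the same form, with $1/(k_r\beta_r)$ in place of $\beta_r$. So Theorem~\ref{thm:chevet} controls an operator and its inverse simultaneously.

\subsection{The distance to the dual space}

All normed spaces in this note are real and finite-dimensional. The Banach--Mazur distance $d(X,Y)$ between two $n$-dimensional spaces is the infimum of $\|W\|\|W^{-1}\|$ over all isomorphisms $W\colon X\to Y$. We refer to the monograph \cite{TJ} and the recent survey \cite{LaSz} for background. Put $d_X=d(X,\ell_2^n)$. John's theorem gives $d_X\le\sqrt n$, and hence $d(X,Y)\le n$. Gluskin \cite{Gl} showed that the last bound has the right order.

How large can the distance be when $Y=X^*$? Passing through $\ell_2^n$ yields
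\begin{equation}
\label{eq:trivial}
d(X,X^*)\le d_X^2\le n,
\end{equation}
whereas the distance between $\ell_1^n$ and $\ell_\infty^n$ is only of order $\sqrt n$. In 1986 Bourgain and Milman \cite{BM} proved that a space and its dual are never as far apart as Gluskin's spaces:
\begin{equation}
\label{eq:BM}
d(X,X^*)\lesssim n^{5/6}\Log^Cn .
\end{equation}
We know of no later improvement of the exponent $5/6$. There is, however, evidence in favour of the exponent $1/2$. The largest ratio of the projective and injective norms on $X\otimes X$ is at least $n/d(X,X^*)$, and it was proved in \cite{ALPSW} that this ratio is always at least $\sqrt n$, up to logarithmic factors. That result does not provide an isomorphism between $X$ and $X^*$.

Our main result says that, up to logarithms, the square in \eqref{eq:trivial} can be removed. The bound does not involve the dimension. Below $K(X)$ is the Gaussian $K$-convexity constant, whose definition is recalled in Section~\ref{sect:decomp}. An operator $W\colon X\to X^*$ is called symmetric if $(Wx)(y)=(Wy)(x)$ for all $x,y\in X$.

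\begin{thm}
\label{thm:main}
For every finite-dimensional normed space $X$ there is a symmetric isomorphism $W\colon X\to X^*$ such that
\[
\|W\|\,\|W^{-1}\|\lesssim K(X)\,d_X\Log d_X\lesssim d_X\Log^2d_X .
\]
\end{thm}

\begin{rem}
\label{rem:sharp}
The first power of $d_X$ is optimal in the whole range $1\le d_X\le\sqrt n$. Indeed, let $X=\ell_1^k\oplus_2\ell_2^{n-k}$ with $1\le k\le n$, so that $d_X=\sqrt k$. By Khintchine's inequality the Rademacher cotype $2$ constant of $X$ is bounded by an absolute constant. That of $X^*$ is at least $\sqrt k$, as the unit vectors of $\ell_\infty^k$ show. Hence $d(X,X^*)\gtrsim\sqrt k$.
\end{rem}

Theorem~\ref{thm:main}, Remark~\ref{rem:sharp} and John's theorem identify the correct exponent in \eqref{eq:BM}.

\begin{cor}
\label{cor:sqrt}
For every $n\ge1$,
\[
\sqrt n\lesssim\sup_{\dim X=n}d(X,X^*)\lesssim\sqrt n\,\Log^2n .
\]
\end{cor}

Whether the logarithmic factors in Theorem~\ref{thm:main} and Corollary~\ref{cor:sqrt} can be removed is left open.

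Call a space self-dual if it is isometric to its dual. Every $X$ lies at distance $d_X$ from the self-dual space $\ell_2^n$. The symmetry of $W$ allows us to find a much closer one.

\begin{cor}
\label{cor:selfdual}
For every finite-dimensional normed space $X$ there is a self-dual space $Y$ with $d(X,Y)\lesssim\sqrt{d_X}\Log d_X$. Moreover,
\[
n^{1/4}\lesssim\sup_{\dim X=n}\ \inf_{Y\text{ self-dual}}d(X,Y)\lesssim n^{1/4}\Log n .
\]
\end{cor}

Let us indicate what is needed to derive Theorem~\ref{thm:main} from Theorem~\ref{thm:chevet}. Chevet-type bounds involve both radii and Gaussian widths. The radii of the unit balls of $X$ and $X^*$ are controlled by a distance ellipsoid. Their widths are controlled by the $\ell$-ellipsoid of Lewis \cite{Le} and Figiel and Tomczak-Jaegermann \cite{FT}. These two ellipsoids may be very different. One can diagonalize them simultaneously and treat separately the groups of axes on which they are nearly proportional; the idea of combining such splittings with random orthogonal maps goes back to \cite{BM}. On a block of dimension $k$, however, the resulting bound for the widths is too large by a factor $n/k$.

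Our main new ingredient, Theorem~\ref{thm:decomp} below, removes this loss. It splits the space orthogonally with respect to a \emph{prescribed} Euclidean structure, in such a way that every block satisfies the width estimate appropriate to its own dimension. To obtain it we replace the extremal problem defining the $\ell$-ellipsoid by a fixed point problem.

Theorem~\ref{thm:chevet} is proved in Section~\ref{sect:chevet}. In Section~\ref{sect:decomp} we state the decomposition theorem, deduce Theorem~\ref{thm:main} from it, and then prove it. Section~\ref{sect:selfdual} is devoted to Corollary~\ref{cor:selfdual}.

\section{Proof of the Chevet-type bound}
\label{sect:chevet}

We equip matrices with the inner product $\langle A,A'\rangle_{\HS}=\tr(A^TA')$. For a random variable $Z$ let $\|Z\|_{\psi_2}=\inf\{u>0\colon\Ex\exp(Z^2/u^2)\le2\}$. For a metric space $(S,\varrho)$ let
\[
\gamma_2(S,\varrho)=\inf\sup_{s\in S}\sum_{l\ge0}2^{l/2}\varrho(s,S_l).
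\]
The infimum runs over admissible sequences $(S_l)$, that is, sequences of subsets of $S$ with $|S_0|=1$ and $|S_l|\le2^{2^l}$. We rely on two standard facts, both proved in \cite[Chapter~2]{Ta}. The first is the generic chaining bound: a centered separable process with $\|Z_s-Z_{s'}\|_{\psi_2}\lesssim\varrho(s,s')$ satisfies
\begin{equation}
\label{eq:chaining}
\Ex\sup_{s\in S}Z_s\lesssim\gamma_2(S,\varrho).
\end{equation}
The second is the majorizing measure theorem: for $S\subset\er^n$ and $\varrho_B(s,s')=\|B(s-s')\|_2$,
\begin{equation}
\label{eq:mm}
\gamma_2(S,\varrho_B)\lesssim\Ex\sup_{s\in S}\langle Bg,s\rangle .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:chevet}]
For an $n\times n$ matrix $A$ put $Z_A=\sum_r\sqrt{k_r}\langle U_r,A\rangle_{\HS}$. The summands are independent and symmetric. By Hoeffding's inequality for subgaussian variables \cite[Proposition~2.6.1]{Ve} and Lemma~\ref{lem:subgauss} below,
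\begin{equation}
\label{eq:ZA}
\|Z_A\|_{\psi_2}^2\lesssim\sum_rk_r\bigl\|\langle U_r,A\rangle_{\HS}\bigr\|_{\psi_2}^2
\lesssim\sum_r\|P_rAP_r\|_{\HS}^2\le\|A\|_{\HS}^2 .
\end{equation}
The process to be estimated is $Z_{\Phi(s,t)}$, where $\Phi$ is the bilinear map
\[
\Phi(s,t)=\sum_r\beta_r(P_rt)(P_rs)^T .
\]
We have
\[
\|\Phi(s,t)\|_{\HS}^2=\sum_r\beta_r^2\|P_rs\|_2^2\|P_rt\|_2^2
\le\min\bigl\{\|s\|_2^2\|Bt\|_2^2,\ \|Bs\|_2^2\|t\|_2^2\bigr\}.
\]
Put $R_S=\sup_{s\in S}\|s\|_2$ and $R_T=\sup_{t\in T}\|t\|_2$. Since $\Phi(s,t)-\Phi(s',t')=\Phi(s,t-t')+\Phi(s-s',t')$, we obtain
\begin{equation}
\label{eq:increments}
\|\Phi(s,t)-\Phi(s',t')\|_{\HS}\le R_S\,\varrho_B(t,t')+R_T\,\varrho_B(s,s')
\qquad\text{for }s,s'\in S,\ t,t'\in T.
\end{equation}

Now we tensorize admissible sequences as in \cite{ALLPT,LS}. Let $(S_l)$ and $(T_l)$ be admissible for $S$ and $T$, and put $l'=\max\{l-1,0\}$. The sets $\Phi(S_{l'}\times T_{l'})$, $l\ge0$, are admissible for $\Phi(S\times T)$. By \eqref{eq:increments}, the distance from $\Phi(s,t)$ to the $l$-th of them is at most $R_S\varrho_B(t,T_{l'})+R_T\varrho_B(s,S_{l'})$. Summing with the weights $2^{l/2}$ and optimizing over both sequences gives
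\[
\gamma_2\bigl(\Phi(S\times T),\|\cdot\|_{\HS}\bigr)\lesssim R_S\,\gamma_2(T,\varrho_B)+R_T\,\gamma_2(S,\varrho_B).
\]
It remains to combine this with \eqref{eq:ZA}, \eqref{eq:chaining} and \eqref{eq:mm}.
\end{proof}

\begin{lem}
\label{lem:subgauss}
Let $U$ be a random reflection of a $k$-dimensional subspace, and let $P$ be the orthogonal projection onto this subspace. Then $\sqrt k\,\|\langle U,A\rangle_{\HS}\|_{\psi_2}\lesssim\|PAP\|_{\HS}$ for every matrix $A$.
\end{lem}

\begin{proof}
Since $U=PUP$, we may assume that $k=n$ and $\|A\|_{\HS}=1$. If $k\le2$, it is enough to note that $|\langle U,A\rangle_{\HS}|\le\sqrt2$. Let $k\ge3$. By concentration on $SO(k)$ (see \cite[Theorem~5.17]{Me}), every function $f$ which is $L$-Lipschitz in the Hilbert--Schmidt metric satisfies $\|f(O)-\Ex f(O)\|_{\psi_2}\lesssim L/\sqrt k$. The function $f(O)=\langle OJO^T,A\rangle_{\HS}$ is $2$-Lipschitz. By invariance $\Ex OJO^T=k^{-1}(\tr J)I$, so $|\Ex f(O)|\le|\tr A|/k\le1/\sqrt k$. Finally, $|\langle U,A\rangle_{\HS}|=|f(O)|$.
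\end{proof}

\section{Orthogonal decompositions of normed spaces}
\label{sect:decomp}

In this section $X=(\er^n,\|\cdot\|_X)$, and $X^*$ is identified with $\er^n$ through the standard inner product. For an $n\times n$ matrix $A$ we set
\[
\ell_X(A)=\Ex\|Ag\|_X .
\]
The norm $\ell_X$ is invariant under right multiplication by orthogonal matrices, and every contraction of $\ell_2^n$ is a convex combination of such matrices. Consequently,
\begin{equation}
\label{eq:monotone}
\ell_X(A)\le\ell_X(A')\qquad\text{if $A,A'$ are commuting symmetric matrices and $0\preceq A\preceq A'$.}
\end{equation}
Jensen's inequality, applied to the absolute values of the coordinates of $g$ in a singular basis of $A$, gives
\begin{equation}
\label{eq:euclid}
\Ex\|Ag\|_2\ge\sqrt{2/\pi}\,\|A\|_{\HS}.
\end{equation}

The Gaussian $K$-convexity constant $K(X)$ is the least number such that
\[
\Bigl(\Ex\Bigl\|\sum_{i\le N}g_i\,\Ex(g_iZ)\Bigr\|_X^2\Bigr)^{1/2}\le K(X)\bigl(\Ex\|Z\|_X^2\bigr)^{1/2}
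\]
for every $N$ and every $X$-valued square integrable function $Z$ of iid standard Gaussian variables $g_1,\dots,g_N$. One has $K(X^*)=K(X)\le d_X$ and $K(Y)\le d(X,Y)K(X)$. Pisier's theorem \cite[Theorem~2.5]{Pi} states that
\begin{equation}
\label{eq:Pisier}
K(X)\lesssim\Log d_X .
\end{equation}

\begin{thm}
\label{thm:decomp}
Assume that $\delta^{-1}\|x\|_2\le\|x\|_X\le\|x\|_2$ for all $x\in\er^n$. Then there are an orthogonal decomposition $\er^n=E_1\oplus\dots\oplus E_m$ and numbers $\alpha_1,\dots,\alpha_m>0$ such that
\[
\ell_X\Bigl(\sum_{r=1}^m\alpha_rP_r\Bigr)\,
\ell_{X^*}\Bigl(\sum_{r=1}^m\frac1{k_r\alpha_r}P_r\Bigr)\lesssim K(X)\Log\delta .
\]
\end{thm}

In particular, \eqref{eq:monotone} shows that $\ell_X(P_r)\ell_{X^*}(P_r)\lesssim k_rK(X)\Log\delta$ for every $r$, however small $k_r$ is. We first deduce the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Identify $X$ with $\er^n$ so that the assumption of Theorem~\ref{thm:decomp} holds with $\delta=d_X$. The unit balls then satisfy $B_X\subset d_XB_2^n$ and $B_{X^*}\subset B_2^n$. Take $E_r$ and $\alpha_r$ from that theorem, and let $U_r$ be independent random reflections of the spaces $E_r$. The symmetric matrices
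\[
W=\sum_r\frac1{k_r\alpha_r}\sqrt{k_r}\,U_r
\qquad\text{and}\qquad
W^{-1}=\sum_r\alpha_r\sqrt{k_r}\,U_r
\]
are inverse to each other, because $U_r^2=P_r$ and $U_rU_{r'}=0$ for $r\ne r'$. We apply Theorem~\ref{thm:chevet} twice, with $S=T=B_X$ and with $S=T=B_{X^*}$, to get
\[
\Ex\|W\|_{X\to X^*}\lesssim d_X\,\ell_{X^*}\Bigl(\sum_r\frac1{k_r\alpha_r}P_r\Bigr),
\qquad
\Ex\|W^{-1}\|_{X^*\to X}\lesssim\ell_X\Bigl(\sum_r\alpha_rP_r\Bigr).
\]
By Markov's inequality, with probability at least $1/3$ neither norm exceeds three times its expectation. For such a realization $\|W\|\|W^{-1}\|\lesssim K(X)d_X\Log d_X$. The second asserted bound follows from \eqref{eq:Pisier}.
\end{proof}

The proof of Theorem~\ref{thm:decomp} requires two auxiliary results. Let $\Delta$ be the compact convex set of positive semidefinite $n\times n$ matrices of trace one. For $V\in\Delta$ let $s(V)=(s_1,\dots,s_n)$ be its eigenvalues, listed in nondecreasing order. This vector depends continuously on $V$ and belongs to
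\[
\Sigma=\Bigl\{s\in\er^n\colon 0\le s_1\le\dots\le s_n,\ \sum_js_j=1\Bigr\}.
\]

The first result is a version of the $\ell$-ellipsoid theorem in which the axes carry weights, and the weights may depend on the unknown ellipsoid. The constant weights $w_j=1/n$ give the classical estimate $\ell_X(V)\ell_{X^*}(V^{-1})\le nK(X)$ of \cite{Le,FT}, and we use $K$-convexity in the same way as in that case. Fixed point theorems were used earlier to construct positions of convex bodies by Pisier \cite[Chapter~7]{Pi} and by Klartag and E.~Milman \cite{KM}.

\begin{prop}
\label{prop:fixed}
Assume that $\|\cdot\|_X$ is continuously differentiable on $\er^n\setminus\{0\}$. Let $w\colon\Sigma\to(0,\infty)^n$ be a continuous map such that $\sum_jw_j(s)=1$ for all $s$. Then there are commuting positive definite matrices $V,Q\in\Delta$ such that
\begin{equation}
\label{eq:fixed}
\ell_X(V)\,\ell_{X^*}(V^{-1}Q)\le K(X).
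\end{equation}
Moreover, writing $s=s(V)$, on the eigenspace of $V$ corresponding to an eigenvalue $\sigma$ we have $Q\succeq\min\{w_j(s)\colon s_j=\sigma\}\,I$.
\end{prop}

\begin{proof}
Write $N=\|\cdot\|_X$. Recall that $\|\nabla N(x)\|_{X^*}=1$ and $\langle\nabla N(x),x\rangle=N(x)$ for $x\ne0$. If $V\in\Delta$, then $Vg\ne0$ almost surely, so we may define
\[
\Gamma(V)=\Ex\bigl[\nabla N(Vg)\,g^T\bigr],\qquad\mu(V)=\frac{V\Gamma(V)}{\ell_X(V)} .
\]
Both maps are continuous on $\Delta$ by dominated convergence. With $Z=\nabla N(Vg)$ we have $\Gamma(V)g=\sum_ig_i\Ex(g_iZ)$, and therefore
\begin{equation}
\label{eq:gradient}
\ell_{X^*}(\Gamma(V))\le K(X^*)=K(X).
\end{equation}
Next, $\tr(V\Gamma(V))=\Ex\langle\nabla N(Vg),Vg\rangle=\ell_X(V)$, so $\tr\mu(V)=1$. For a skew-symmetric matrix $A$ the function $t\mapsto\ell_X(Ve^{tA})$ is constant. Since $N$ is Lipschitz, we may differentiate it under the expectation at $t=0$, which gives
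\[
0=\Ex\langle\nabla N(Vg),VAg\rangle=\langle V\Gamma(V),A\rangle_{\HS}.
\]
Thus $\mu(V)$ is symmetric.

For $V\in\Delta$ and $s=s(V)$ define a nonempty convex subset of $\Delta$ by
\[
\mathcal Q(V)=\conv\bigl\{O\diag(w(s))O^T\colon O\in O(n),\ V=O\diag(s)O^T\bigr\}.
\]
Every $Q\in\mathcal Q(V)$ is positive definite, commutes with $V$, and satisfies the asserted lower bound on the eigenspaces of $V$. The set of pairs $(V,O)\in\Delta\times O(n)$ with $V=O\diag(s(V))O^T$ is compact. Hence, by the continuity of $w$ and Carath\'eodory's theorem, the graph of $\mathcal Q$ is compact.

Let $\pi$ be the nearest point projection from the space of symmetric matrices onto $\Delta$. The set-valued map
\[
(V,Q)\longmapsto\bigl\{\pi\bigl(V+Q-\mu(V)\bigr)\bigr\}\times\mathcal Q(V)
\]
of the compact convex set $\Delta\times\Delta$ into itself has a closed graph and nonempty convex values. By Kakutani's theorem \cite{Ka} it has a fixed point $(V,Q)$. Then $Q\in\mathcal Q(V)$, and the symmetric matrix $M=Q-\mu(V)$ satisfies
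\[
\tr M=0\qquad\text{and}\qquad\langle M,V'-V\rangle_{\HS}\le0\quad\text{for all }V'\in\Delta .
\]

Let $\lambda$ be the largest eigenvalue of $M$. The first condition gives $\lambda\ge0$ and the second gives $\langle M,V\rangle_{\HS}=\lambda$. So the positive semidefinite matrices $\lambda I-M$ and $V$ are orthogonal, which means that $M=\lambda I$ on the range of $V$. Let $P$ be the orthogonal projection onto $\ker V$. Since $PV=0$, we have $P\mu(V)=0$, and thus
\[
0=\tr M=\lambda\operatorname{rank}V+\tr(PQ).
\]
As $Q$ is positive definite, this forces $P=0$ and $\lambda=0$. Hence $V$ is invertible and $M=0$. In other words, $\Gamma(V)=\ell_X(V)V^{-1}Q$, and \eqref{eq:fixed} follows from \eqref{eq:gradient}.
\end{proof}

Now we choose the weights. Given $D\ge2$ and a nonzero vector $s$ with $0\le s_1\le\dots\le s_n$, put
\begin{equation}
\label{eq:defS}
S_j=S_j(s)=\max\Bigl\{\frac{\sqrt j\,\|s\|_2}{D},\ \max_{i\le j}\,(j-i+1)s_i\Bigr\},\qquad j=1,\dots,n.
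\end{equation}
The numbers $S_j$ are positive, nondecreasing in $j$, and continuous and homogeneous in $s$. The second term in \eqref{eq:defS} will produce the blocks. The first one serves to make the next estimate independent of $n$.

\begin{lem}
\label{lem:budget}
There is an absolute constant $C_0$ such that, for all $s$ and $D$ as above,
\[
1+\sum_{j=1}^n\frac{s_j}{S_j}\le C_0\ln D .
\]
\end{lem}

\begin{proof}
We may assume that $\|s\|_2=1$. Then $\sqrt j/D\le S_j\le\sqrt n$, because $(j-i+1)s_i\le\|s\|_1\le\sqrt n$. We divide the indices into four groups.

Let $J_1=\{j\colon s_j\le1/(D\sqrt n)\}$. Then
\[
\sum_{j\in J_1}\frac{s_j}{S_j}\le\frac1{\sqrt n}\sum_{j\le n}\frac1{\sqrt j}\le2 .
\]
Let $J_2=\{j\colon s_j>D/\sqrt n\}$. This is a final segment of $\{1,\dots,n\}$ with at most $n/D^2\le n/4$ elements. So for $j\in J_2$ we have $S_j\ge\sqrt n/(2D)$, and
\[
\sum_{j\in J_2}\frac{s_j}{S_j}\le2\sum_{j\in J_2}\frac{D}{\sqrt n}\,s_j\le2\sum_{j\in J_2}s_j^2\le2 .
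\]
Let $J_3=\{j\notin J_1\cup J_2\colon j\le n/D^4\}$. Then
\[
\sum_{j\in J_3}\frac{s_j}{S_j}\le\frac{D^2}{\sqrt n}\sum_{j\le n/D^4}\frac1{\sqrt j}\le2 .
\]

The remaining indices form an interval $J_4$, on which
\[
\frac1{D\sqrt n}<s_j\le\frac D{\sqrt n}\qquad\text{and}\qquad\frac{\sqrt n}{D^3}\le S_j\le\sqrt n .
\]
Split $J_4$ into at most $2\log_2D+1$ intervals $\{p,\dots,q\}$ with $s_q\le2s_p$. Fix one of them, and put $k=q-p+1$ and $x=S_p/s_p$. For $p\le j\le q$ we have $S_j\ge s_p\max\{x,j-p+1\}$. Therefore
\[
\sum_{j=p}^q\frac{s_j}{S_j}\le\sum_{i=1}^k\frac2{\max\{x,i\}}
\le\int_0^k\frac{2\,dt}{\max\{x,t\}}
\le2+2\ln\frac{\max\{x,k\}}x\le2+2\ln\frac{S_q}{S_p}.
\]
Since $(S_j)$ is nondecreasing, the logarithms $\ln(S_q/S_p)$ add up to at most $3\ln D$. So $J_4$ contributes at most $4\log_2D+2+6\ln D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
There is a norm, smooth away from the origin, which lies between $\frac12\|\cdot\|_X$ and $\|\cdot\|_X$. Passing to it changes $\delta$, $K(X)$, $\ell_X$ and $\ell_{X^*}$ by factors of at most $2$. We may thus assume that $\|\cdot\|_X$ itself is smooth away from the origin.

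Put $D=C_1\delta^3$ and $\Lambda=C_0\ln D$, so that $\Lambda\lesssim\Log\delta$. Here $C_1\ge2$ is an absolute constant, chosen so large that
\begin{equation}
\label{eq:choiceD}
D>2\delta^2\Lambda .
\end{equation}
Such a choice is possible since $\ln D\le(\ln C_1+3)\delta$. We apply Proposition~\ref{prop:fixed} with the weights
\[
w_j(s)=\Bigl(\frac1n+\frac{s_j}{S_j}\Bigr)\Bigl(1+\sum_{i=1}^n\frac{s_i}{S_i}\Bigr)^{-1}.
\]
They are positive, continuous and add up to one. By Lemma~\ref{lem:budget}, $w_j(s)\ge s_j/(\Lambda S_j)$. Let $V$ and $Q$ be the resulting matrices, and let $s=s(V)$ and $F=V^{-1}Q$. Then $s_1>0$, the matrix $F$ is positive definite and commutes with $V$, and
\begin{equation}
\label{eq:VF}
\ell_X(V)\,\ell_{X^*}(F)\le K(X).
\end{equation}

Fix an orthonormal basis $(e_j)$ with $Ve_j=s_je_j$. Call an index $j$ \emph{terminal} if $j=n$ or $s_j<s_{j+1}$. For such $j$ the orthogonal projection $\Pi_j$ onto $\operatorname{span}(e_1,\dots,e_j)$ is a spectral projection of $V$, so it commutes with $F$. Since $S_i\le S_j$ for $i\le j$, the last assertion of Proposition~\ref{prop:fixed} yields
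\begin{equation}
\label{eq:Flower}
F\succeq\frac1{\Lambda S_j}\,\Pi_j\qquad\text{for every terminal }j.
\end{equation}

We claim that
\begin{equation}
\label{eq:secondterm}
S_j=\max_{i\le j}\,(j-i+1)s_i\qquad\text{for every terminal }j.
\end{equation}
Indeed, $\|\cdot\|_X\ge\delta^{-1}\|\cdot\|_2$ and $\|\cdot\|_{X^*}\ge\|\cdot\|_2$. Hence \eqref{eq:VF}, \eqref{eq:euclid} and \eqref{eq:Flower} give
\[
\delta\ge K(X)\ge\frac2\pi\cdot\frac{\|V\|_{\HS}}\delta\cdot\|F\|_{\HS}
\ge\frac{\|s\|_2}{2\delta}\cdot\frac{\sqrt j}{\Lambda S_j}.
\]
By \eqref{eq:choiceD} it follows that $S_j>\sqrt j\,\|s\|_2/D$, which proves \eqref{eq:secondterm}.

We construct the blocks starting from the largest eigenvalues. Put $j_1=n$. Given a terminal index $j_r$, use \eqref{eq:secondterm} to choose $i_r\le j_r$ with $S_{j_r}=(j_r-i_r+1)s_{i_r}$, and set
\[
E_r=\operatorname{span}(e_{i_r},\dots,e_{j_r}),\qquad\alpha_r=s_{i_r}.
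\]
Thus $S_{j_r}=k_r\alpha_r$. If $i_r=1$, we stop and put $m=r$. Otherwise $s_{i_r-1}<s_{i_r}$, since in the case of equality the index $i_r-1$ would give a larger value in \eqref{eq:secondterm}. So $j_{r+1}=i_r-1$ is terminal and the construction continues.

This yields an orthogonal decomposition of $\er^n$ into spectral subspaces of $V$. The projections $P_r$ commute with $V$ and with $F$. By the choice of $\alpha_r$ and by \eqref{eq:Flower} with $j=j_r$,
\[
\sum_{r=1}^m\alpha_rP_r\preceq V\qquad\text{and}\qquad\sum_{r=1}^m\frac1{k_r\alpha_r}P_r\preceq\Lambda F .
\]
In view of \eqref{eq:monotone} and \eqref{eq:VF}, the product in the assertion is at most $\Lambda K(X)\lesssim K(X)\Log\delta$.
\end{proof}

\section{Distance to self-dual spaces}
\label{sect:selfdual}

To obtain Corollary~\ref{cor:selfdual} we take a geometric mean of the norms of $X$ and $X^*$, after identifying the two spaces by means of $W$. The construction is Asplund's averaging procedure \cite{As}. We include the argument because the bilinear form defined by $W$ need not be positive.

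\begin{lem}
\label{lem:asplund}
If $W\colon X\to X^*$ is a symmetric isomorphism, then there is a self-dual space $Y$ with $d(X,Y)^2\le\|W\|\|W^{-1}\|$.
\end{lem}

\begin{proof}
Let $X=(\er^n,N)$ and view $W$ as a symmetric matrix. After multiplying $W$ by a scalar we have $\|W\|=\|W^{-1}\|=\lambda$. For a norm $M$ on $\er^n$ put
\[
M^\#(x)=\sup\{\langle Wx,y\rangle\colon M(y)\le1\}.
\]
The operation $\#$ reverses inequalities, and $(cM)^\#=c^{-1}M^\#$ for $c>0$. The symmetry of $W$ gives $M^{\#\#}=M$. If $M^\#=M$, then $W$ is an isometry of $(\er^n,M)$ onto its dual. Our assumption reads $\lambda^{-1}N\le N^\#\le\lambda N$.

For two norms $M,L$ define the norms
\[
\mathcal A(M,L)=\Bigl(\frac{M^2+L^2}2\Bigr)^{1/2},\qquad\mathcal H(M,L)=\mathcal A(M^\#,L^\#)^\# .
\]
Both means are nondecreasing in each argument and equal $M$ when $L=M$. Moreover $\mathcal H\le\mathcal A$, since
\[
\langle Wx,y\rangle\le\tfrac12\bigl(M(x)M^\#(y)+L(x)L^\#(y)\bigr)\le\mathcal A(M,L)(x)\,\mathcal A(M^\#,L^\#)(y).
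\]
Starting from a pair of norms $(M_0,L_0)$, let $M_{i+1}=\mathcal A(M_i,L_i)$ and $L_{i+1}=\mathcal H(M_i,L_i)$. For $i\ge1$ we have $L_i\le L_{i+1}\le M_{i+1}\le M_i$, so both sequences converge pointwise to norms. The recursion for $M_i$ shows that the two limits coincide. Denote the common limit by $\mathcal G(M_0,L_0)$. It is nondecreasing in each argument.

If $(M_0,L_0)=(N,cN)$, then $(M_i,L_i)=(a_iN,b_iN)$ with $a_ib_i=c$ for all $i$. Hence $\mathcal G(N,cN)=\sqrt c\,N$. Consequently the norm $M=\mathcal G(N,N^\#)$ satisfies
\[
\lambda^{-1/2}N\le M\le\lambda^{1/2}N .
\]
For the initial pair $(N,N^\#)$ induction gives $L_i=M_i^\#$. Applying $\#$ to $L_i\le M\le M_i$, where $i\ge1$, we get $L_i\le M^\#\le M_i$. Letting $i\to\infty$ shows that $M^\#=M$. Thus $Y=(\er^n,M)$ is self-dual and $d(X,Y)\le\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:selfdual}]
Both upper bounds follow from Theorem~\ref{thm:main}, Lemma~\ref{lem:asplund} and John's theorem. If $Y$ is self-dual, then
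\[
d(X,X^*)\le d(X,Y)\,d(Y^*,X^*)=d(X,Y)^2 .
\]
For $X=\ell_1^n$ this inequality and Remark~\ref{rem:sharp} give $d(X,Y)\gtrsim n^{1/4}$.
\end{proof}

\end{document}
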